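\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}\newcommand{\D}{\mathcal D}
\newcommand{\LL}{\mathcal L}\newcommand{\CC}{\mathcal C}
\newcommand{\e}{\varepsilon}\newcommand{\ba}{\mathbf a}
\newcommand{\fh}{\mathfrak h}
\newcommand{\HK}{\operatorname{HK}}\newcommand{\st}{\operatorname{st}}

\title{\bfseries Monochromatic sums and products in $[N,N^C]$}
\author{Claude}
\date{Autonomous unpublished manuscript}

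\begin{document}
\maketitle

\begin{abstract}
\noindent Fix $k,r\in\N$. We show that there is a constant $C$ such that, for all $N\ge2$, every $r$-coloring of $[N,N^C]$ contains $x_1<\dots<x_k$ whose subset sums and subset products have a single color. We also show that, for large $N$, every $r$-coloring of $[N]$ contains at least $N^\gamma$ such tuples. Both statements are best possible apart from the values of $C$ and $\gamma>0$. The sums may be replaced by rational linear combinations, which proves a conjecture of Prendiville on the equation $a(x^2-y^2)=bz^2+cw$.
\end{abstract}

\tableofcontents

\section{Introduction}

Hindman \cite{Hin} asked whether every finite coloring of $\N$ admits, for each $k$, integers $x_1<\dots<x_k$ whose nonempty subset sums and subset products all have the same color. Moreira \cite{Mor} found monochromatic triples $\{x,x+y,xy\}$, and Bowen \cite{Bow} treated $\{x,y,x+y,xy\}$ for two colors. The analogue over $\Q$ is due to Bowen and Sabok \cite{BS} for $k=2$ and to Alweiss \cite{AlwQ} in general. The conjecture itself was proved in September 2026 in a preprint of OpenAI \cite{OAI}.

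Once a pattern is known to be partition regular, one wants to know where its monochromatic copies lie and how many there are. A partition regular homogeneous linear system has a monochromatic solution in every interval $[N,CN]$, by dilation, and Frankl, Graham and R\"odl \cite{FGR} showed that a positive proportion of its solutions are monochromatic. Prendiville \cite{Pre} called for a nonlinear counting theory and developed one for diagonal equations. The equation $xy=z$ was studied in \cite{ACOS}.

For a pattern containing $\{x,y,xy\}$, the most one can hope for is a copy in $[N,N^C]$ and $N^\gamma$ copies in $[N]$. Alweiss \cite{AlwP} proved that $\{x,x+y,xy\}$ is partition regular in the semiring of polynomials with nonnegative integer coefficients and no constant term. Evaluating at $N$ puts a monochromatic copy of this triple in $[N,N^C]$. He conjectured that every polynomial pattern that is partition regular in $\N$ is partition regular in that semiring \cite[Section 4]{AlwP}. For Hindman's pattern this predicts a copy in $[N,N^C]$. To our knowledge the prediction was open for three or more colors, even when $k=2$.

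The configurations found in \cite{OAI} cannot give such bounds, because they satisfy $x_2>e^{x_1}$. If the integers up to $\log N$ are red and the rest of $[N]$ is blue, then at most $(\log N)^{1+o(1)}$ monochromatic configurations are of that kind. In this paper we prove both polynomial bounds, for all $k$ and any number of colors.

\subsection{Statement of main results}

\begin{Theorem}\label{T:range}
For all $k,r\in\N$ there is $C$ with the following property. For every $N\ge2$ and every $r$-coloring of the integers in $[N,N^C]$, there are $x_1<\dots<x_k$ whose nonempty subset sums and subset products lie in this interval and have the same color.
\end{Theorem}

We prove a counting version for a larger pattern. For a finite set $\F\subset\Q$ and $x\in\N^k$, let
\[
\CC_\F(x)=\Big\{\prod_{l\in I}x_l:\emptyset\ne I\subseteq[k]\Big\}\cup
\Big\{x_l+\sum_{j<l}c_jx_j: l\in[k],\ c_j\in\F\Big\}.
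\]

\begin{Theorem}\label{T:main}
For all $k,r$ and $\F$ there is $C$ such that the following holds for every $\e>0$ and all sufficiently large $N$. For every $r$-coloring of the integers in $[N,N^C]$ there is $M\in[N,N^C]$ such that $\CC_\F(x)$ is contained in a color class for at least $M^{1-\e}$ tuples $x_1<\dots<x_k$ with $x_1\cdots x_k\le M$.
\end{Theorem}

Taking $\F=\{0,1\}$ gives Theorem~\ref{T:range} for large $N$, and the remaining $N$ are covered by enlarging $C$. Applying Theorem~\ref{T:main} at $\lfloor N^{1/C}\rfloor$ gives the next result.

\begin{Corollary}\label{C:count}
For all $k,r$ and $\F$ there is $\gamma>0$ such that, for large $N$, every $r$-coloring of $[N]$ has at least $N^\gamma$ tuples $x_1<\dots<x_k$ with $\CC_\F(x)$ monochromatic.
\end{Corollary}

These statements have the right shape when $k\ge2$. There are only $M^{1+o(1)}$ tuples with product at most $M$. An interval $[X,X^2)$ contains no triple $\{x,y,xy\}$, and coloring by such intervals shows that $C\ge2^r$ and $\gamma\le2^{1-r}$. Our proof gives no explicit $C$, and it does not decide Alweiss's conjecture about polynomials.

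The rational coefficients let us settle \cite[Conjecture 1.11]{Pre}.

\begin{Corollary}
For all nonzero integers $a,b,c$, the equation $a(x^2-y^2)=bz^2+cw$ is partition regular. Moreover, for each $r$ there is $\gamma>0$ such that, for large $N$, every $r$-coloring of $[N]$ has at least $N^\gamma$ monochromatic solutions.
\end{Corollary}

\begin{proof}
Put $c_\pm=b/c\pm c/(4a)$ and apply Corollary~\ref{C:count} with $k=2$ and $\F=\{0,c_+,c_-\}$. Take $(x,y,z,w)=(x_2+c_+x_1,\ x_2+c_-x_1,\ x_1,\ x_1x_2)$.
\end{proof}

This was the only case left open in \cite[Theorem 1.10]{Pre}. Hence an equation $\sum_ia_ix_i^2=\sum_jb_jy_j$, with nonzero integer coefficients and both sums nonempty, is partition regular exactly when a nonempty subfamily of the $a_i$ or of the $b_j$ sums to zero. The case $x^2-y^2=z^2+w$ was already known, by \cite[Theorem 1.13]{Pre} and \cite{OAI}.

The outline of our proof is that of \cite{OAI}. We take from there the chains and divisor weights, the division into a modelling step and an alignment step, the Ramsey selection of scales, and the plan of comparing cubes along rough progressions in order to lift shifts to a nilpotent group. The successive choice of multipliers goes back to \cite{AlwQ}. The two principles of \cite{OAI} are stated for exponentially separated scales, so we do not use them, and we prove what is needed here.

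The main obstacle at polynomial scales is the removal of the conditions on the products. In \cite{Ric,GS,OAI} this is done by inserting prime factors and applying the Cauchy--Schwarz inequality. Below $N^C$ that saves a factor of at most about $\log\log N$, whereas the divisor weights lose a power of $\log N$.

We use instead the idea behind the density theorem of Richter and Tsinas \cite{RT}. They apply the Cauchy--Schwarz inequality to a \emph{highly divisible} dilation parameter, and they choose its range after the structured components of the coloring are known. In our setting, such a parameter saves a factor $2^{(\log\log N)^2}$ while having size only $N^{o(1)}$. Choosing it after the structured components lets it absorb their periods, so that no concatenation theorem is needed.

\subsection{Construction of the random configuration}

Fix $k\ge2$, $r$ and $\F\supseteq\{0,1\}$, and put
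\[
\LL=\{(l,c):2\le l\le k,\ c\in\F^{l-1}\setminus\{0\}\},\qquad s=2^{2^k-1}|\LL|+k-2,\qquad J=4^{s+3}.
\]
Let $n=n(k,r)$ be the integer from Lemma~\ref{L:chain}.

We work in an ultrapower of $\R$ and fix an unlimited integer $N$. Colorings, finite averages and functions on the integers are internal. We write $O(1)$ for a quantity with a standard bound and $o(1)$ for an infinitesimal. ``Almost surely'' refers to Loeb measure. By transfer, it suffices to find a standard $C$ for which Theorem~\ref{T:main} holds at every such $N$, with $M^{1-o(1)}$ in place of $M^{1-\e}$.

Call an integer \emph{small} if its absolute value is at most $N^{o(1)}$. Put
\[
w=\frac{\log N}{\log\log N},\qquad W=\prod_{p\le w}p,\qquad R=\lfloor(\log\log N)^2\rfloor.
\]
Let $V$ be the product of the first $R$ primes, and let $\D$ be the set of divisors of $V^{R^2}$. The integers $W$, $R!$ and $V^{R^2}$ are small.

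Let $J\le\theta_1<\dots<\theta_n$ be standard powers of $J$, to be chosen later. Choose independently $d=(d_1,\dots,d_n)$ uniformly from $\D^n$, and each $t_i$ uniformly from the integers in $[N^{\theta_i},2N^{\theta_i})$ coprime to $W$. A set as a subscript denotes a product, as in $t_B=\prod_{i\in B}t_i$, except that $\theta_B=\sum_{i\in B}\theta_i$.

\begin{Definition}
A \emph{block} is a set $B\subseteq[n]$ with $|B|\ge2$. Its \emph{pivot} is $\max B$, and its \emph{tail} is $B^-=B\setminus\{\max B\}$. A \emph{chain} is a list of blocks $B_1,\dots,B_k$, with pivots $i_1,\dots,i_k$, such that
\[
B_1^-<\dots<B_k^-<i_1<\dots<i_k .
\]
Here $A<B$ means $\max A<\min B$.
\end{Definition}

Each $x_l$ will be a small, highly divisible multiple of $t_{B_l}$. For a block $B$, let $U_B$ be the set of integers in $[N^{\theta_B},2^nN^{\theta_B})$ coprime to $W$, and define
\[
\nu_B(u)=\E\big(t_{B^-}1_{t_{B^-}\mid u}\big).
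\]
Conditioning on $t_{B^-}$ gives
\begin{equation}\label{E:dom}
\PP(t_B=u)\le 2^n\nu_B(u)/|U_B|.
\end{equation}

\subsection*{Structure of the paper}
Section 2 gathers the results that we quote and proves that $\nu_B$ is pseudorandom. Section 3 reduces Theorem~\ref{T:main} to three analytic propositions, which are proved in Sections 4, 5 and 6.

\subsection*{Notation}
We write $[L]=\{1,\dots,L\}$, $\st$ for the standard part, and $\|\cdot\|_{\R/\Z}$ for the distance to the nearest integer. Averages over finite sets are uniform unless a law is specified. The function $\tau_n$ counts ordered factorizations into $n$ factors.

\section{Preliminaries}

\subsection{Uniformity norms and nilsequences}

A \emph{$j$-cube} is a tuple $(m+\omega\cdot v)_{\omega\in\{0,1\}^j}$ with integer parameters $m,v_1,\dots,v_j$. For a real function $f$ on a progression $P$, let $\|f\|_{U^j(P)}^{2^j}$ be the average of $\prod_\omega f(m+\omega\cdot v)$ over the $j$-cubes in $P$.

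A \emph{nilsequence} on $P$ is a function $F(g^mx)$ of the index $m$ in $P$. Here $G/\Gamma$ is a standard nilmanifold with $G$ connected, simply connected and of step at most $s$, and $F$ is real with Lipschitz norm $O(1)$. The elements $g$ and $x$ need not be standard.

\begin{Theorem}\label{T:inv}
Let $P$ be a progression of unlimited length.
\begin{enumerate}
\item[(a)] \cite[Corollary 11.6]{GT1} If $\E_P|f|=O(1)$ and $\|f\|_{U^{s+1}(P)}=o(1)$, then $\E_Pf\phi=o(1)$ for every nilsequence $\phi$.
\item[(b)] \cite{GTZ}, \cite[Theorem 5.1]{DK} Suppose that $\nu\ge0$, $\|\nu-1\|_{U^{2s+2}(P)}=o(1)$, $|f|\le1+\nu$ and $\|f\|_{U^{s+1}(P)}\ge\delta$, where $\delta>0$ is standard. Then $\E_Pf\phi\ge c(\delta)>0$ for a nilsequence $\phi$ with $|\phi|\le1$. The nilmanifold, the Lipschitz bound and $c(\delta)$ depend only on $s$ and $\delta$.
\end{enumerate}
\end{Theorem}

\subsection{Equidistribution and recurrence}

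Let $G/\Gamma$ be a standard nilmanifold with a filtration $G=G_0=G_1\supseteq\dots\supseteq G_{s+1}=\{1\}$ by connected rational subgroups. A polynomial sequence has an expansion $p(m)=p_0p_1^m\cdots p_s^{\binom ms}$ with $p_j\in G_j$.

A \emph{$j$-horizontal character} is a continuous homomorphism $\xi\colon G_j\to\R$ that vanishes on $G_{j+1}$ and on every $[G_i,G_{j-i}]$, and is integral on $G_j\cap\Gamma$. We call $p$ \emph{$L$-irrational} if $L^j\|\xi(p_j)\|_{\R/\Z}$ is unlimited for every $j\ge1$ and every nontrivial standard $j$-horizontal character $\xi$. Passing from $p(m)$ to $p(m_0+tm)$ multiplies $\xi(p_j)$ by $t^j$ \cite[Appendix A]{GT2}.

The group $\HK^j(G_\bullet)\le G^{\{0,1\}^j}$ is generated by the tuples that equal some $g\in G_i$ on a face of codimension $i$ and equal $1$ elsewhere. If an element of this group is supported on one vertex, then its entry there lies in $G_j$.

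The following is the ultralimit form of the factorization and counting lemmas of Green and Tao \cite[Lemmas 2.9 and 2.10, Theorem 1.11]{GT2}. The system of cubes is translation invariant, so it has the flag property required in the corrected version of that paper.

\begin{Theorem}\label{T:GT}
Let $L$ be unlimited.
\begin{enumerate}
\item[(a)] Every polynomial sequence factors as $p=p_{\rm sm}p_{\rm irr}p_{\rm rat}$ with the following properties. On $[2L]$, the sequence $p_{\rm sm}$ is bounded and has increments $O(1/L)$. The sequence $p_{\rm irr}$ is $L$-irrational in a standard connected rational filtered subgroup $H_\bullet$. The points $p_{\rm rat}(m)\Gamma$ are standard and rational, and have a standard period.
\item[(b)] Let $p$ be $L$-irrational in $H_\bullet$, and let $x_\omega\in G/\Gamma$ be standard rational points. Let $(m,v)$ range over a coset of a standard finite index sublattice of $\Z^{j+1}$, within a convex subset of $[-O(L),O(L)]^{j+1}$ of volume $\gg L^{j+1}$. Then the standard part of $(p(m+\omega\cdot v)x_\omega)_\omega$ is distributed according to the invariant measure on the compact orbit $\HK^j(H_\bullet)(x_\omega)_\omega$.
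\end{enumerate}
\end{Theorem}

In (b), the counting lemma is applied to the lattice in $H$ that fixes every $x_\omega$. Irrationality is unaffected by passing to a commensurable lattice.

\begin{Theorem}[Leibman \cite{Lei}]\label{T:Lei}
For all $D\in\N$ and $\delta>0$ there is $\Lambda_0$ with the following property. Suppose that $\varphi_1,\dots,\varphi_D$ generate a nilpotent group of class at most $s$ acting on a set with an invariant mean $\mathfrak m$, and that $\mathfrak m(Z)\ge\delta$. Then there are $z\in Z$ and $\lambda\in[\Lambda_0]$ such that $\varphi_\alpha^\lambda z\in Z$ for all $\alpha$.
\end{Theorem}

Leibman's theorem concerns measure-preserving actions. The bound $\Lambda_0$ follows from compactness of the space of invariant measures on $\{0,1\}^{\mathcal N}$, where $\mathcal N$ is the free nilpotent group of class $s$ on $D$ generators.

We also need the following selection lemma from \cite{AlwQ,OAI}.

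\begin{Lemma}\label{L:chain}
There is $n$ such that every $r$-coloring of the nonempty subsets of $[n]$ admits a chain for which all sets $\bigcup_{l\in I}B_l$, with $\emptyset\ne I\subseteq[k]$, have the same color.
\end{Lemma}

\begin{proof}
By Folkman's theorem there is $n_0$ such that every $r$-coloring of $[n_0]$ has $b_1,\dots,b_k\ge2$ whose subset sums lie in $[n_0]$ and have one color. By Ramsey's theorem, if $n$ is large, then $[n]$ has a subset of size $n_0$ within which the color of a set depends only on its size. Take a chain in this subset with $|B_l|=b_l$.
\end{proof}

\subsection{Correlations of the divisor weights}

Put $\eta=1/\log\log N$. Counting multiples shows that $\PP(e\mid t_i)\ll1/e$ for $e\le N^{1/2}$, and that $\PP(e\mid t_i)\ll(\log w)/e$ for all $e$. Hence
\begin{equation}\label{E:div}
\PP(e\mid t_{B^-})\ll\frac{\tau_n(e)}{e}\min\{e^\eta,(\log w)^n\},
\end{equation}
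and this probability vanishes unless $(e,W)=1$. The divisor bound gives
\begin{equation}\label{E:sup}
\nu_B(u)\le N^{o(1)}\qquad(0<u\le N^{O(1)}).
\end{equation}

We took $w$ close to $\log N$ in order to have
\begin{equation}\label{E:bad}
\sum_{p\mid\Delta,\ p>w}p^{O(\eta)-1}=o(1)\qquad(0<|\Delta|\le N^{O(1)}).
\end{equation}
Indeed, the primes in $(w,\log N]$ contribute $o(1)$ by Mertens' theorem. There are $O(\log N/\log\log N)$ larger prime divisors of $\Delta$, and each contributes $O(1/\log N)$. By \eqref{E:div} and \eqref{E:bad}, $t_{B^-}$ is almost surely coprime to any given such $\Delta$, and hence to an independent copy of itself.

\begin{Lemma}\label{L:corr}
Let $D\le4^{s+1}$, and let $b_1,\dots,b_D$ be integers of size at most $N^{O(1)}$. Then
\[
\E_{u\in U_B}\prod_{j\le D}\nu_B(u+b_j)\le(\log N)^{O(1)}.
\]
If the $b_j$ are distinct, then this average is $1+o(1)$.
\end{Lemma}

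\begin{proof}
Let $y_1,\dots,y_D$ be independent copies of $t_{B^-}$. Their least common multiple $[y]$ is coprime to $W$, and it is at most $N^{\theta_B/2}$ by the choice of $J$. So the average equals
\[
(1+o(1))\ \E\Big(\frac{y_1\cdots y_D}{[y]}\,1_{\mathcal E}\Big),
\]
where $\mathcal E$ is the event that $(y_i,y_j)\mid b_i-b_j$ for all $i,j$. By \eqref{E:div}, this is at most
\[
O\big((\log w)^{nD}\big)\sum_{y_j\le N^{O(1)}}\frac{\tau_n(y_1)\cdots\tau_n(y_D)}{[y]}\le(\log N)^{O(1)}.
\]

Now let the $b_j$ be distinct. The $y_j$ are almost surely pairwise coprime, which gives the lower bound. Put $\Delta=\prod_{i<j}(b_i-b_j)$, and let $e_j$ be the part of $y_j$ composed of primes dividing $\Delta$. On $\mathcal E$ we have $y_1\cdots y_D/[y]=e_1\cdots e_D/[e]$. By \eqref{E:div}, the tuples $e\ne(1,\dots,1)$ contribute
\[
\ll\sum_{e\ne(1,\dots,1)}\frac{\prod_j\tau_n(e_j)e_j^\eta}{[e]}
=\prod_{p\mid\Delta,\ p>w}\big(1+O(p^{D\eta-1})\big)-1.
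\]
This is $o(1)$ by \eqref{E:bad}.
\end{proof}

\begin{Corollary}\label{C:lin}
\begin{enumerate}
\item[(a)] Let $u_l\in U_{B_l}$, for $l\in[k]$, and finitely many variables $m_\alpha\in[L]$ be independent and uniform, where $L\ge N$. Consider at most $4^{s+1}$ affine forms with values in $[1,N^{O(1)}]$. Suppose that each is $u_l$ plus an integer affine form in $u_1,\dots,u_{l-1}$ and the $m_\alpha$, for some $l$, and evaluate $\nu_{B_l}$ at it. The product of these weights has mean at most $(\log N)^{O(1)}$. If the forms are distinct, the mean is $1+o(1)$.
\item[(b)] If $q\ge1$ is small, $N\le L\le N^{\theta_B/2}$ and $2\le j\le2s+2$, then
\[
\E_{u\in U_B}\|\nu_B-1\|^{2^j}_{U^j(u+q[L])}=o(1).
\]
\end{enumerate}
\end{Corollary}

\begin{proof}
For (a), apply Lemma~\ref{L:corr} to $u_k,u_{k-1},\dots,u_1$ in turn. Two distinct forms with the same $l$ agree with probability $O(1/N)$, and this event is negligible by \eqref{E:sup}. For (b), expand the norm and average over $u$ first. All but a proportion $O(1/L)$ of the cubes have distinct vertices.
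\end{proof}

\section{Analytic reformulation of the main result}

\begin{Definition}
Let $\sigma\ge J$ be a standard power of $J$, and let $q$ be a small positive multiple of $W$. A \emph{cell} is the intersection of an interval $[jN^\sigma,(j+1)N^\sigma)$ with a residue class modulo $q$. A function $\phi$ on $\D^n\times\Z$ is \emph{$\sigma$-structured with modulus $q$} if $\phi(d,\cdot)$ is a nilsequence on every cell, for every $d$, with one nilmanifold and one Lipschitz bound throughout.
\end{Definition}

The modulus can be replaced by any small multiple, and $\sigma$ can be decreased. The $\sigma$-structured functions, with all moduli allowed, form an algebra closed under composition with Lipschitz functions.

Given small integers $Q_1,\dots,Q_n$, a block $B$, a standard $\mu\in\N$ and a color class $E$, put
\[
f_{B,\mu,E}(d,u)=\nu_B(u)\,1_E(\mu Q_Bd_Bu).
\]

\begin{Definition}
Let $\Lambda\subset\N^n$ be a standard finite set, and let $\e>0$ be standard. A \emph{system of $\e$-models} consists of:
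\begin{itemize}
\item powers of $J$ with $J\le\theta_1<\sigma_1<\theta_2<\dots<\sigma_{n-1}<\theta_n$;
\item small positive multiples $q_0,\dots,q_n$ of $W$, and the integers
\begin{equation}\label{E:Q}
Q_a=R!\,q_a\,V^{nR^2}Q_{a+1}\cdots Q_n\qquad(a\in[n]);
\end{equation}
\item a function $\psi_{B,\mu,E}\colon\D^n\times\Z\to[0,1]$ for every block $B$, every $\mu\in\{\lambda_B:\lambda\in\Lambda\}$ and every color class $E$.
\end{itemize}
These must satisfy two conditions.
\begin{enumerate}
\item[(M1)] If $B$ has pivot $i$, then $\psi_{B,\mu,E}$ is $\sigma_{i-1}$-structured with modulus $q_a$, for every $0\le a<\min B$.
\item[(M2)] If $a=\max B^-$ and $\phi$ is $\sigma_a$-structured with $|\phi|\le1$, then
\[
\big|\E_{d\in\D^n}\E_{u\in U_B}(f_{B,\mu,E}-\psi_{B,\mu,E})\,\phi\big|\le\e .
\]
\end{enumerate}
\end{Definition}

For $\lambda\in\Lambda$, put $h_i=\lambda_iQ_id_i$. For nonempty $A\subseteq[n]$ and a block $B$, write $A\prec B$ if the two sets are disjoint, $\min A<\min B$ and $\max A<\max B$. By \eqref{E:Q},
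\begin{equation}\label{E:ratio}
c\,h_A/h_B\in jq_{\min A}\Z\qquad(A\prec B,\ c\in\F,\ j\in\N\text{ standard}).
\end{equation}
In a chain, $B_j\prec B_l$ whenever $j<l$. For a chain and $(l,c)\in\LL$, put
\[
x_l=h_{B_l}t_{B_l},\qquad Y_{l,c}=t_{B_l}+\sum_{j<l}c_j\frac{h_{B_j}}{h_{B_l}}t_{B_j}.
\]
Thus $Y_{l,c}$ is an integer, and $h_{B_l}Y_{l,c}=x_l+\sum_{j<l}c_jx_j$.

\begin{Proposition}[Existence of models]\label{P:exist}
For all $\Lambda$ and $\e$ there is a standard $K$, independent of $N$ and of the coloring, such that a system of $\e$-models exists with $\theta_n\le J^K$.
\end{Proposition}

\begin{Proposition}[Counting]\label{P:count}
There is a function $\kappa$, depending only on $k,r,\F$, with $\kappa(\e)\to0$ as $\e\to0$ and with the following property. Take a system of $\e$-models, $\lambda\in\Lambda$, a chain and a color class $E$. Write $f_l$ and $\psi_l$ for the functions with index $(B_l,\lambda_{B_l},E)$. Then
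\[
\Big|\E\prod_{\emptyset\ne I\subseteq[k]}1_E(x_I)\Big(\prod_{(l,c)\in\LL}f_l(d,Y_{l,c})-\prod_{(l,c)\in\LL}\psi_l(d,Y_{l,c})\Big)\Big|\le\kappa(\e).
\]
\end{Proposition}

\begin{Proposition}[Alignment]\label{P:align}
There is a finite $\Lambda\subset\N^n$, depending only on $k,r,\F$, with the following property. For every system of models and every standard $\rho>0$, with probability at least $1/2$ there is $\lambda\in\Lambda$ such that
\[
\psi_{B,\lambda_B,E}(d,t_B)>3\rho\quad\Longrightarrow\quad
\psi_{B,\lambda_B,E}\Big(d,\ t_B+\sum_{A\prec B}c_A\frac{h_A}{h_B}t_A\Big)>\rho
\]
for all blocks $B$, all color classes $E$ and all choices of $c_A\in\F$.
\end{Proposition}

\begin{proof}[Proof of Theorem~\ref{T:main} assuming Propositions~\ref{P:exist}--\ref{P:align}]
Take $\Lambda$ from Proposition~\ref{P:align}. Let $K_1$ be the number of triples $(B,\mu,E)$, and let $K_2$ be the number of triples $(\lambda,\text{chain},E)$. Put $\rho=(2^{n+5}K_1)^{-1}$, and choose $\e\le\rho$ with $\kappa(\e)<\rho^{|\LL|}/(8K_2)$. Take $K$ from Proposition~\ref{P:exist} and put $C=J^{K+1}$. These constants depend only on $k,r,\F$.

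Given a coloring of $[N,N^C]$, take a system of $\e$-models with $\theta_n\le J^K$. Let $\psi=\psi_{B,\mu,E}$. Compose $\psi$ with a Lipschitz function into $[0,1]$ that equals $1$ on $[0,3\rho]$ and vanishes beyond $4\rho$, and call the result $\phi$. By \eqref{E:dom} and (M2),
\[
\PP\big(\mu Q_Bd_Bt_B\in E,\ \psi(d,t_B)\le3\rho\big)\le2^n\,\E f_{B,\mu,E}\phi\le2^n(4\rho+\e).
\]
So, with probability at least $1/4$, none of these $K_1$ events occurs and Proposition~\ref{P:align} supplies some $\lambda$.

In that case, color each nonempty $A\subseteq[n]$ by the color of $h_At_A$ and apply Lemma~\ref{L:chain}. We obtain a chain and a class $E$ containing every $x_I$. In particular $x_l\in E$, so $\psi_l(d,t_{B_l})>3\rho$. It follows that $\psi_l(d,Y_{l,c})>\rho$ for all $(l,c)\in\LL$.

By the pigeonhole principle and Proposition~\ref{P:count}, some fixed $\lambda$, chain and $E$ satisfy
\[
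\E\prod_I1_E(x_I)\prod_{(l,c)\in\LL}f_l(d,Y_{l,c})\ge\frac{\rho^{|\LL|}}{8K_2}.
\]
The integrand vanishes unless $\CC_\F(x)\subseteq E$, and it is at most $N^{o(1)}$ by \eqref{E:sup}. Hence, for some fixed $d$, we have $\CC_\F(x)\subseteq E$ with probability at least $N^{-o(1)}$.

Put $\theta=\sum_l\theta_{B_l}$. By \eqref{E:dom} and \eqref{E:sup}, each value of $x$ has probability at most $N^{-\theta+o(1)}$. So there are at least $N^{\theta-o(1)}$ monochromatic tuples. Each is increasing and has product $N^{\theta+o(1)}$. Take $M$ to be the largest of these products.
\end{proof}

\section{Proof of the existence of models}

\begin{Lemma}\label{L:orth}
If $\phi$ is $\sigma$-structured, then $\E_d\E_{u\in U_B}(\nu_B-1)\phi=o(1)$.
\end{Lemma}

\begin{proof}
Let $q$ be the modulus of $\phi$. By \eqref{E:sup}, we may insert an inner average over the window $u+q[N]$, at the cost of $o(1)$. Almost every window lies in one cell and, by Corollary~\ref{C:lin}(b), satisfies $\|\nu_B-1\|_{U^{s+1}}=o(1)$. On such windows the inner average is $o(1)$ by Theorem~\ref{T:inv}(a). On every window it is $O(1+\|\nu_B-1\|_{U^{s+1}})$, so Corollary~\ref{C:lin}(b) shows that the other windows are negligible.
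\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:exist}]
Fix $B,\mu,E$, and suppose that $Q_i$ and $\theta_i$ are given for $i\in B$. Write $f=f_{B,\mu,E}$. Let $\mathcal H_\sigma$ be the closure, in the Loeb $L^2$ space of $\D^n\times U_B$, of the standard parts of the $\sigma$-structured functions. It is the $L^2$ space of a sub-$\sigma$-algebra.

By Lemma~\ref{L:orth}, every nonnegative $\sigma$-structured $\phi$ satisfies $0\le\E f\phi\le\E\phi+o(1)$. Hence there is a unique $f^\sigma\in\mathcal H_\sigma$ such that
\[
\st\E f\phi=\langle f^\sigma,\st\phi\rangle
\]
for all $\sigma$-structured $\phi$, and it satisfies $0\le f^\sigma\le1$. If $\sigma'<\sigma$, then $f^\sigma$ is the projection of $f^{\sigma'}$ onto $\mathcal H_\sigma$. Thus
\begin{equation}\label{E:pyth}
\|f^{\sigma'}-f^\sigma\|_2^2=\|f^{\sigma'}\|_2^2-\|f^\sigma\|_2^2 .
\end{equation}

We now choose $q_a$ for $a=n,n-1,\dots,0$. Suppose that $Q_{a+1},\dots,Q_n$ are known. Consider every block $B\subseteq(a,n]$, every $\mu$ and $E$, and every choice of $\sigma$ and of increasing $(\theta_i)_{i\in B}$ from $\{J,\dots,J^K\}$. For each, fix a $\sigma$-structured function with values in $[0,1]$ that lies within $\e/3$ of $f^\sigma$ in $L^2$, keeping the choices already made. Let $q_a$ be the product of $W$ and the moduli of these finitely many functions. If $a\ge1$, define $Q_a$ by \eqref{E:Q}.

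It remains to choose the exponents. For each $(B,\mu,E)$, color the subsets of $\{J,\dots,J^K\}$ of size $|B|+1$ as follows. Take the second largest element as $\sigma$ and the others as $(\theta_i)_{i\in B}$, and assign the color $\lfloor9\e^{-2}\|f^\sigma\|_2^2\rfloor$. If $K$ is large in terms of $n,r,\Lambda,\e$, then Ramsey's theorem gives $2n-1$ elements that are homogeneous for all these colorings. Name them $\theta_1<\sigma_1<\dots<\theta_n$.

For a block $B$ with pivot $i$, let $\psi_{B,\mu,E}$ be the chosen approximation to $f^{\sigma_{i-1}}$. Then (M1) holds. If $a=\max B^-$, then homogeneity and \eqref{E:pyth} give $\|f^{\sigma_a}-f^{\sigma_{i-1}}\|_2\le\e/3$, and (M2) follows.
\end{proof}

We will use (M2) in the following form.

\begin{Lemma}\label{L:unif}
Let $f$ and $\psi$ have index $(B,\mu,E)$ in a system of $\e$-models. Put $a=\max B^-$ and $L=(s+1)N^{2\sigma_a}$. For every small positive multiple $q$ of $W$,
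\[
\E_d\E_{u\in U_B}\|(f-\psi)(d,\cdot)\|_{U^{s+1}(u+q[L])}^{2^{s+1}}\le\kappa_0(\e),
\]
where $\kappa_0$ depends only on $s$ and $\kappa_0(\e)\to0$ as $\e\to0$.
\end{Lemma}

\begin{proof}
Suppose that the norm is at least $\delta$ with probability at least $\delta$. By Corollary~\ref{C:lin}(b), we can discard a set of probability $o(1)$ so that $\|\nu_B-1\|_{U^{2s+2}}=o(1)$ on the remaining windows.

For each $u_0$, the windows $u+q[L]$ with $u\in u_0+[q]+qL\Z$ tile $\Z$. By averaging, we can choose $u_0$ so that Theorem~\ref{T:inv}(b) applies to a proportion at least $\delta/2$ of the pairs $(d,u)$ with $u\in U_B$ in this tiling. Let $\phi$ be the resulting nilsequence on each of these windows, and let it be $0$ elsewhere.

Redefine $\phi$ to be $0$ on each cell of scale $\sigma_a$ and modulus $q$ that meets two windows. This affects a proportion at most $N^{-1}$ of the points. Now $\phi$ is $\sigma_a$-structured, so (M2) gives $\e\ge\delta c(\delta)/3$.

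Thus, if $\e<\delta c(\delta)/3$, the norm is less than $\delta$ outside a set of probability $\delta$. It is always at most $2+\|\nu_B-1\|_{U^{s+1}}$. By Corollary~\ref{C:lin}(b), the average in the statement is $O(\delta)$.
\end{proof}

\section{Proof of the counting statement}

\begin{proof}[Proof of Proposition~\ref{P:count}]
Write $u_l=t_{B_l}$. By telescoping, it suffices to bound
\[
\mathcal I=\E\prod_I1_E(x_I)\,\Phi(d,u),\qquad \Phi(d,u)=\prod_{(l,c)\in\LL}\phi_{l,c}(d,Y_{l,c}),
\]
where each $\phi_{l,c}$ satisfies $|\phi_{l,c}|\le1+\nu_{B_l}$ and one of them is $f_l-\psi_l$. Set $\Phi(d,u)=0$ for $d\notin\D^n$. By \eqref{E:dom} and Corollary~\ref{C:lin}(a), we have $\E_u|\Phi(d,u)|=O(1)$ for every $d$. In this proof, the constants implied by $\ll$ depend only on $k,r,\F$.

\medskip
\emph{Step 1: removing the products.}
For each nonempty $I\subseteq[k]$, fix $\beta_I\in\Z^k$ with distinct coordinates and $\sum_{l\in I}\beta_{I,l}=0$. Let $\ba=(a_I)_I$ consist of independent uniform divisors of $V$. Define $\ba d$ by multiplying each coordinate $d_{i_l}$ by $\prod_Ia_I^{\beta_{I,l}}$.

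This changes each of $O(R)$ prime exponents by $O(1)$, and each exponent is uniform on $R^2+1$ values. So replacing $d$ by $\ba d$ changes $\mathcal I$ by $O(1/R)$.

After this replacement, $x_I$ does not depend on $a_I$. Apply the Cauchy--Schwarz inequality once for each $I$, with $d$ and $u$ fixed, and then apply Jensen's inequality. With $P=2^k-1$, we get
\begin{equation}\label{E:box}
|\mathcal I|^{2^P}\le\E_{\ba^0,\ba^1}\E_d\,\mathcal J+o(1),\qquad
\mathcal J=\E_u\prod_{\omega\in\{0,1\}^P}\Phi(\ba^\omega d,u).
\end{equation}
Here $\ba^0,\ba^1$ are independent copies of $\ba$, and $\ba^\omega=(a_I^{\omega_I})_I$, with superscripts indicating the copy. We may assume that every $\ba^\omega d$ lies in $\D^n$, since otherwise $\mathcal J=0$.

The linear forms that occur in $\mathcal J$ are
\[
u_l+\sum_{j<l}c_j\prod_I(a_I^{\omega_I})^{\beta_{I,j}-\beta_{I,l}}\,\frac{h_{B_j}}{h_{B_l}}u_j .
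\]
Forms with the same $\omega$ are distinct. Suppose that two forms agree and that their indices $\omega$ differ in coordinate $I$. Since $c\ne0$ and $\beta_I$ has distinct coordinates, this determines $a_I^0$ from the other dilations.

So the forms are all distinct, except for a set of $(\ba^0,\ba^1)$ that does not depend on $d$ and has probability $O(2^{-R})$. By \eqref{E:dom} and Corollary~\ref{C:lin}(a), that set contributes at most
\[
2^{-R}(\log N)^{O(1)}=o(1)
\]
to \eqref{E:box}. This is the step that requires many dilations. From now on, fix $(\ba^0,\ba^1)$ outside that set.

\medskip
\emph{Step 2: choosing directions.}
Make each $u_l$ uniform on $U_{B_l}$ by inserting its density as an additional factor. Then
\[
\mathcal J=\E_u\prod_{\alpha=0}^{s+1}\phi_\alpha(Y_\alpha(u)).
\]
The forms $Y_\alpha$ are distinct, and $Y_\alpha$ is $u_{l(\alpha)}$ plus a combination of earlier variables. In particular, no two are proportional. We have
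\[
|\phi_\alpha|\ll\nu_\alpha:=\tfrac12(1+\nu_{B_{l(\alpha)}}).
\]
Number the factors so that $\phi_0=(f_l-\psi_l)(\ba^0d,\cdot)$, where $l=l(0)$.

We can write $Y_\alpha(u)=Y'_\alpha(h_{B_1}u_1,\dots,h_{B_k}u_k)/h_{B_{l(\alpha)}}$. The forms $Y'_\alpha$ do not depend on $d$, and their coefficients have small numerators and denominators. Choose vectors $z_\alpha\in\Z^k$ with small entries such that $Y'_{\alpha'}(z_\alpha)=0$ exactly when $\alpha'=\alpha$. Rescale them so that $Y'_0(z_\alpha)$ is the same small positive integer $\Delta$ for all $\alpha\ge1$. Put
\[
\bar h=W\prod_{i\le n}\lambda_iQ_iV^{R^2},\qquad
v_\alpha=\big(\bar h\,h_{B_l}z_{\alpha,j}/h_{B_j}\big)_{j\le k}\in W\Z^k,\qquad q=\bar h\Delta.
\]
Then $Y_{\alpha'}(v_\alpha)=0$ exactly when $\alpha'=\alpha$, and $Y_0(v_\alpha)=q$ for $\alpha\ge1$. Note that $q$ is small and does not depend on $d$.

\medskip
\emph{Step 3: removing the other forms.}
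This is the weighted generalized von Neumann argument of Green and Tao \cite{GT1}. Put $a=\max B_l^-$ and $L=N^{2\sigma_a}$. In a chain every pivot exceeds $a$, so $L\le N^{\theta_{i_1}/2}$. By \eqref{E:sup}, we may therefore replace $u$ by $u+\sum_{\alpha\ge1}m_\alpha v_\alpha$, with each $m_\alpha$ uniform in $[L]$.

The factor $\phi_\alpha$ does not depend on $m_\alpha$. For $\alpha=1,\dots,s+1$ in turn, bound all current copies of $\phi_\alpha$ by $\nu_\alpha$, and apply the Cauchy--Schwarz inequality with this weight to duplicate $m_\alpha$. Each weight used has mean $1+o(1)$ by Corollary~\ref{C:lin}(a). We obtain
\[
|\mathcal J|^{2^{s+1}}\ll\E\,\Pi\,\Xi+o(1),\qquad
\Pi=\prod_{\omega\in\{0,1\}^{s+1}}\phi_0\Big(Y_0(u)+q\sum_{\alpha\ge1}m_\alpha^{\omega_\alpha}\Big).
\]
Here $\Xi$ is the product, over $\alpha\ge1$, of the $2^s$ distinct weights
\[
\nu_\alpha\Big(Y_\alpha\Big(u+\sum_{\alpha'\ge1,\ \alpha'\ne\alpha}m_{\alpha'}^{\omega_{\alpha'}}v_{\alpha'}\Big)\Big).
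\]

Next replace $u$ by $u+m_0v_0$, with $m_0$ uniform in $[L]$. This does not change $\Pi$. Let $\Pi^+$ be $\Pi$ with $\nu_0$ in place of $\phi_0$. Then
\[
|\E\,\Pi(\Xi-1)|^2\ll\E\,\Pi^+\cdot\E\,\Pi^+\,|\E_{m_0}\Xi-1|^2+o(1)=o(1).
\]
Indeed, expanding the square gives averages of at most $(s+2)2^{s+1}\le4^{s+1}$ weights at distinct forms, and each of these averages is $1+o(1)$.

Finally, $Y_0(u)-u_l$ is a multiple of $W$ of size at most $N^{\theta_{i_l}/2}$, so in $\E\,\Pi$ we may replace $Y_0(u)$ by $u_l$. The average of $\Pi$ over the $m_\alpha^0,m_\alpha^1$ is then
\[
\ll\|\phi_0\|_{U^{s+1}(u_l+q[(s+1)L])}^{2^{s+1}}.
\]
To see this, embed the indices in a cyclic group of size $\asymp L$. There the box norm of a function of $m_1+\dots+m_{s+1}$ is its Gowers norm, and multiplying by the cutoffs $1_{[L]}(m_\alpha)$ cannot increase a box norm.

Now average over $d$. The map $d\mapsto\ba^0d$ is injective, so Lemma~\ref{L:unif} gives $\E_d|\mathcal J|^{2^{s+1}}\ll\kappa_0(\e)+o(1)$. Together with \eqref{E:box}, this proves the proposition.
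\end{proof}

\section{Proof of the alignment statement}

\subsection{Shifts along rough progressions}

Let $X=G/\Gamma$ be a standard filtered nilmanifold, and let $T$ be a standard automorphism of $G$ preserving $\Gamma$. Let $\zeta$ be a sequence in $X$ indexed by $[L]$. The \emph{$j$-cube law} of $\zeta$ on a progression $P\subseteq[L]$ is the law of $(\st\zeta(m+\omega\cdot v))_\omega$ for a uniform $j$-cube in $P$. Let $\widetilde T$ act as $T$ on the coordinates with $\omega_1=1$, and as the identity on the others.

We call $\zeta$ \emph{$T$-stationary} if all its cube laws are $\widetilde T$-invariant on every progression with $\gg L$ terms. This is a countable conjunction of internal conditions. Indeed, fix a list of continuous test functions that is dense for each $j$. Let $(\mathrm S_M)$ say that, on every progression with at least $L/M$ terms, $\widetilde T$ changes the averages of the first $M$ test functions by at most $1/M$. Stationarity means that $(\mathrm S_M)$ holds for all standard $M$.

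\begin{Lemma}\label{L:stat}
Let $B$ be a block with pivot $i$, and put $L=N^{3\theta_{i-1}}$ and $L'=2^nN^{\theta_{B^-}}L$. Let $p$ be a polynomial sequence in $G$ with $Tp(m)=p(m+y)$, where $y=o(L')$ is divisible by every standard positive integer. Then almost every value $t$ of $t_{B^-}$ has the following property: for all $m_0\in[L']$, the sequence $m\mapsto p(m_0+tm)\Gamma$ is $T$-stationary on $[L]$.
\end{Lemma}

\begin{proof}
Factor $p$ at scale $L'$ by Theorem~\ref{T:GT}(a). Let $p_j$ be the coefficients of $p_{\rm irr}$. Fix a nontrivial $j$-horizontal character $\xi$ and a standard $M$, and consider the internal set of $t$ with $\|t^j\xi(p_j)\|_{\R/\Z}\le ML^{-j}$.

Suppose that this set contains coprime $t,t'$. Then $\xi(p_j)$ lies within $O((L')^{-j})$ of two fractions with denominators $t^j$ and $(t')^j$. Since $tt'=o(L')$, the fractions are equal, and hence they are integers. This contradicts $L'$-irrationality.

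Two independent copies of $t_{B^-}$ are almost surely coprime, so the set is null. Taking a countable union, we see that for almost every $t$, all the sequences $p_{\rm irr}(m_0+tm)$ are $L$-irrational. Fix such a $t$.

A progression in $[L]$ with $\gg L$ terms has a standard difference $e$. Its image $P$ under $m\mapsto m_0+tm$ has difference $et$. Let $P'$ have the same endpoints as $P$ and difference $e$. We claim that $p(m)\Gamma$ has the same cube laws on $P$ and on $P'$.

Let $\pi$ be the period of $p_{\rm rat}\Gamma$. It is coprime to $t$, because $(t,W)=1$. So the pair consisting of $\st((m,v)/L')$ and $(m,v)\bmod\pi$ has the same law for cubes in $P$ and in $P'$. Fix the residue, and restrict $(m,v)/L'$ to a short standard box. Then $p_{\rm rat}\Gamma$ is constant at each vertex, and $p_{\rm sm}$ is nearly constant. Theorem~\ref{T:GT}(b) gives the same law for the cube of $p_{\rm irr}p_{\rm rat}\Gamma$ in both cases. Shrinking the boxes proves the claim.

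On $P'$, applying $\widetilde T$ amounts to replacing $v_1$ by $v_1+y$. Since $e\mid y$ and $y=o(L')$, this changes an infinitesimal proportion of the set of cubes.
\end{proof}

\subsection{Simultaneous recurrence}

\begin{Lemma}\label{L:rec}
For all standard $D$ and $\delta>0$ there is $\Lambda_0(D,\delta)$ with the following property. For $\alpha\in[D]$, let $\zeta_\alpha$ be a $T_\alpha$-stationary polynomial orbit on $[L]$ in a standard filtered nilmanifold $X_\alpha$ of degree at most $s$, where $L$ is unlimited. Let $F_\alpha$ be a real function on $X_\alpha$ with Lipschitz norm $O(1)$, and let $\rho'>\rho''$ be standard. Then, for all but a proportion $\delta$ of $m\in[L]$, there is $\lambda\in[\Lambda_0]$ such that
\[
F_\alpha(\zeta_\alpha(m))>\rho'\ \Longrightarrow\ F_\alpha(T_\alpha^\lambda\zeta_\alpha(m))>\rho''\qquad\text{for all }\alpha.
\]
\end{Lemma}

\begin{proof}
Take $\Lambda_0$ from Theorem~\ref{T:Lei}, with density $2^{-D-1}\delta$. Factor the joint orbit $\zeta=(\zeta_\alpha)_\alpha$ by Theorem~\ref{T:GT}(a). By overspill, there is an unlimited $M=o(L)$ such that $p_{\rm irr}$ is $(L/M)$-irrational and every $\zeta_\alpha$ satisfies $(\mathrm S_{M^2})$.

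Partition $[L]$ into progressions of diameter $\asymp L/M$ whose difference is the period of $p_{\rm rat}\Gamma$. It suffices to treat one of them. On it, $p_{\rm rat}\Gamma$ and $\st p_{\rm sm}$ are constant. After conjugating by $\st p_{\rm sm}$, Theorem~\ref{T:GT}(b) gives a connected filtered group $H_\bullet$ and a point $x=(x_\alpha)$ with the following property. For every $j$, the $j$-cube law of $\zeta$ is the invariant measure on the compact orbit $\HK^j(H_\bullet)(x,\dots,x)$. In particular, $\st\zeta(m)$ is distributed according to the invariant measure $\mu$ on $Hx$.

\medskip
\emph{Step 1: the action of $T_\alpha$.}
Let $\pi_\alpha$ be the coordinate projection, and put $H_{\alpha,i}=\pi_\alpha H_i$ and $H_\alpha=H_{\alpha,1}$. The $j$-cube law of $\zeta_\alpha$ is supported on an orbit of $\mathcal K=\HK^j(H_{\alpha,\bullet})$, and $\widetilde T_\alpha$ preserves this orbit. So the connected groups $\mathcal K$ and $\widetilde T_\alpha\mathcal K$ have a common orbit. Stabilizers are discrete, and therefore the two groups are equal.

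Let $g\in H_{\alpha,i}$ with $i\ge1$, and take $j=i+1$. Let $\mathbf g\in\mathcal K$ equal $g$ on the face $\omega_2=\dots=\omega_j=1$ and equal $1$ elsewhere. Then $\widetilde T_\alpha(\mathbf g)\mathbf g^{-1}\in\mathcal K$ is supported on one vertex. Hence
\begin{equation}\label{E:raise}
T_\alpha(g)g^{-1}\in H_{\alpha,i+1}\qquad(g\in H_{\alpha,i}).
\end{equation}
The case $j=1$ also gives $T_\alpha x_\alpha=g_\alpha x_\alpha$ for some $g_\alpha\in H_\alpha$. Thus
\[
T_\alpha(gx_\alpha)=\varphi_\alpha(g)x_\alpha,\qquad\text{where }\varphi_\alpha(g)=T_\alpha(g)g_\alpha .
\]

\medskip
\emph{Step 2: lifting to a nilpotent group.}
Identify $H$ with its Lie algebra $\fh$ by the exponential map. Choose linear coordinates adapted to the filtration, giving weight $i$ to the coordinates on $\fh_i/\fh_{i+1}$. Let $\Theta(\fh)$ be the group of maps that add to each coordinate a polynomial of strictly smaller weighted degree. It does not depend on the choice of adapted coordinates.

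This group acts faithfully on the polynomials of weighted degree at most $s$, and trivially on the successive quotients by degree. So it is nilpotent of class at most $s$. By the Baker--Campbell--Hausdorff formula, it contains all left and right translations of $H$.

Define $\Theta(\fh_\alpha)$ in the same way. By \eqref{E:raise}, the linear map $T_\alpha$ satisfies $(T_\alpha-1)\fh_{\alpha,i}\subseteq\fh_{\alpha,i+1}$. Hence $\varphi_\alpha\in\Theta(\fh_\alpha)$.

The projection $\pi_\alpha$ maps each $\fh_i$ onto $\fh_{\alpha,i}$. So it splits, and $\fh\cong\fh_\alpha\oplus\ker\pi_\alpha$ as filtered vector spaces. The map $\hat\varphi_\alpha=\varphi_\alpha\times\mathrm{id}$ lies in $\Theta(\fh)$ and satisfies $\pi_\alpha\hat\varphi_\alpha=\varphi_\alpha\pi_\alpha$. Consequently, the $\alpha$th coordinate of $\hat\varphi_\alpha^\lambda(g)x$ is $T_\alpha^\lambda((gx)_\alpha)$.

\medskip
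\emph{Step 3: recurrence.}
Since $\Theta(\fh)$ is amenable, there is a $\Theta(\fh)$-invariant mean $\mathfrak m$ on the set $H$. Its image under $g\mapsto gx$ defines an $H$-invariant probability measure on $Hx$, which must be $\mu$. So $\mathfrak m\{g:gx\in O\}\ge\mu(O)$ for every open $O\subseteq Hx$.

Put $\rho=(\rho'+\rho'')/2$, and replace each $F_\alpha$ by its standard part. Let $O$ be the set of $z\in Hx$ such that, for every $\lambda\in[\Lambda_0]$, some $\alpha$ satisfies
\[
F_\alpha(z_\alpha)>\rho>F_\alpha(T_\alpha^\lambda z_\alpha).
\]
This set is open, and it contains $\st\zeta(m)$ for every exceptional $m$. It remains to show that $\mu(O)<\delta/2$.

Otherwise there is $Z\subseteq H$ with $\mathfrak m(Z)\ge2^{-D-1}\delta$ and $Zx\subseteq O$, on which each statement ``$F_\alpha((gx)_\alpha)>\rho$'' has a constant truth value. Theorem~\ref{T:Lei} gives $g\in Z$ and $\lambda\in[\Lambda_0]$ with $\hat\varphi_\alpha^\lambda(g)\in Z$ for all $\alpha$. By Step 2, this contradicts $gx\in O$.
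\end{proof}

\subsection{Choice of the multipliers}

\begin{Lemma}\label{L:stage}
Fix $1\le a<i\le n$ and standard $\rho'>\rho''$. For $\alpha\in[D]$, let $\psi_\alpha$ be a model whose block $B_\alpha\subseteq(a,i]$ has pivot $i$. Let $b_\alpha$ and $y_\alpha$ be multiples of $W$, of size at most $N^{2\theta_{i-1}}$, that depend only on $d$ and on the $t_j$ with $j<i$ and $j\notin B_\alpha$. Assume that $y_\alpha/q_a$ is divisible by every standard positive integer.

Then, for almost all $(d,t_1,\dots,t_{i-1})$, the following has conditional Loeb probability at least $1-\delta$: there is $\lambda\in[\Lambda_0(D,\delta)]$ such that, for all $\alpha$,
\[
\psi_\alpha(d,t_{B_\alpha}+b_\alpha)>\rho'\ \Longrightarrow\ \psi_\alpha(d,t_{B_\alpha}+b_\alpha+\lambda y_\alpha)>\rho''.
\]
\end{Lemma}

\begin{proof}
Put $q=q_a$ and $L=N^{3\theta_{i-1}}$. Fix $\alpha$ and drop it from the notation. By (M1), on each cell of scale $\sigma_{i-1}$ and modulus $q$ we can write $\psi(d,u_0+qm)=F(g^mg_0\Gamma)$.

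Give $G$ its lower central filtration, and let $\mathcal G$ be the group of polynomial sequences $\Z\to G$. It is a connected, simply connected nilpotent Lie group. Its $\Gamma$-valued elements form a lattice $\Gamma'$, and its $G_j$-valued elements form a rational filtration of degree at most $s$. Let $T$ be the shift on $\mathcal G$, and let $F'$ be the function on $\mathcal G/\Gamma'$ obtained by evaluating at $0$ and applying $F$. Define
\[
p(m)=\big(\lambda\mapsto g^{m+\lambda y/q}g_0\big)\in\mathcal G.
\]
This is a polynomial sequence, and $Tp(m)=p(m+y/q)$. As long as the argument stays in the cell,
\[
\psi(d,u_0+qm+\lambda y)=F'(T^\lambda p(m)\Gamma').
\]
For $m\in[L]$, let $\zeta(m)\in\mathcal G/\Gamma'$ be the point attached in this way to the integer $t_{B^-}(t_i+qm)+b$. We claim that, almost surely, these integers and their shifts by standard multiples of $y$ lie in one cell, and $\zeta$ is $T$-stationary.

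Condition on $d$ and on the $t_j$ with $j\notin B$. This fixes $b$ and $y$. Partition $\Z$ into progressions $I$ with difference $q$ and $L'$ terms, where $L'$ is as in Lemma~\ref{L:stat}. Only $O(|U_B|/L')$ of them can contain $t_B+b$. Almost surely $(t_{B^-},q)=1$. Given such a value of $t_{B^-}$, each $I$ contains $t_B+b$ with probability $O(L'/|U_B|)$.

Since $qL'=o(N^{\sigma_{i-1}})$, all but a proportion $o(1)$ of these $I$ lie in one cell, together with their two neighbors on each side. Fix a standard $M$. For each such $I$, Lemma~\ref{L:stat} shows that the values of $t_{B^-}$ for which $(\mathrm S_M)$ fails at some starting point in $I$ have probability $o(1)$. Summing over $I$, we see that $(\mathrm S_M)$ fails with probability $o(1)$. This proves the claim.

Now apply Lemma~\ref{L:rec} to the sequences $\zeta_\alpha$. Almost surely, the conclusion fails for at most a proportion $\delta$ of the values in $t_i+q[L]$. The law of $t_i$ changes by $o(1)$ under these shifts, so Fubini's theorem for Loeb measures completes the proof.
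\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:align}]
We take $\lambda_a=\prod_{i>a}\lambda_{i,a}$, with $\lambda_{i,a}\in[\Lambda_{i,a}]$. The factors are chosen in stages $(i,a)$, with $i$ increasing and, for each $i$, with $a$ decreasing from $i-1$ to $1$. Put $\rho_a=(1+2a/n)\rho$.

At stage $(i,a)$ we impose one condition for each of the following choices:
\begin{itemize}
\item values of all the future factors $\lambda_{i',a'}$ with $i'>i$;
\item a block $B\subseteq(a,i]$ with pivot $i$, and a color class $E$;
\item coefficients $c_A\in\F$ for $A\prec B$.
\end{itemize}
Define $b$ and $y$ by
\[
b=\sum_{A\prec B,\ \min A>a}c_A\frac{h_A}{h_B}t_A,\qquad
\lambda_{i,a}\,y=\sum_{A\prec B,\ \min A=a}c_A\frac{h_A}{h_B}t_A .
\]
With $\psi=\psi_{B,\lambda_B,E}$, the condition is
\begin{equation}\label{E:cond}
\psi(d,t_B+b)>\rho_a\ \Longrightarrow\ \psi(d,t_B+b+\lambda_{i,a}y)>\rho_{a-1}.
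\end{equation}
None of $\psi,b,y$ depends on any $\lambda_{i,a'}$ with $a'\le a$. For fixed values of the earlier factors, they satisfy the hypotheses of Lemma~\ref{L:stage}, by \eqref{E:ratio} and because each $A$ is disjoint from $B$.

The number of conditions has a bound $D_i$ that depends only on $n,r,\F$ and the $\Lambda_{i',a'}$ with $i'>i$. So we may define, by downward induction on $i$ and then on $a$,
\[
\delta_{i,a}=\Big(4n^2\prod_{a<a'<i}\Lambda_{i,a'}\Big)^{-1},\qquad
\Lambda_{i,a}=\Lambda_0(D_i,\delta_{i,a}).
\]
This defines a finite set $\Lambda$ depending only on $k,r,\F$.

At each stage, take the least $\lambda_{i,a}$ satisfying all the conditions, if there is one. The factors $\lambda_{i',a'}$ with $i'<i$ are then functions of $(d,t_1,\dots,t_{i-1})$. The almost sure statement of Lemma~\ref{L:stage} holds simultaneously for their finitely many possible values. A union bound over the values of $\lambda_{i,a'}$ with $a'>a$ shows that stage $(i,a)$ is reached and fails with probability at most $1/(4n^2)+o(1)$.

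Hence all stages succeed with probability at least $1/2$. In that case, given $B$ with pivot $i$, apply \eqref{E:cond} for $a=\min B-1,\dots,1$ in turn. Since $\rho_a\le3\rho$ and $\rho_0=\rho$, this gives the required implication.
\end{proof}

\end{document}
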